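# The finiteness length of S-arithmetic groups over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ we give a necessary and sufficient condition for an $S$-arithmetic subgroup of an arbitrary linear algebraic group over a number field to be of type $F_n$. The condition is a finite computation with weights of Lie algebra homology. For $n=2$ it is Abels' criterion for finite presentability. We also determine the finiteness length and the homological $\Sigma$-invariants of finitely generated solvable subgroups of $GL_d(\mathbb Q)$, and prove Witzel's conjecture on the $\Sigma$-invariants of Borel groups.

## 1. Introduction

### Known results

A group is of type $F_n$ if it has a classifying space with finite $n$-skeleton. Type $FP_n$ is the homological analogue, taken over $\mathbb Z$. A long-standing problem is to decide which $S$-arithmetic groups have these properties; see the survey [Bu]. Over number fields the following is known.

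- For reductive groups, $S$-arithmetic subgroups are of type $F_\infty$ (Borel–Serre [BS]).
- Tiemeyer [Ti] reduced the general problem to the compactness properties $C_n$ and $CP_n$ of $p$-adic groups. These are the locally compact versions of $F_n$ and $FP_n$ [AT]. In particular, $C_1$ is compact generation and $C_2$ is compact presentability.
- Abels [Ab] solved the case $n=2$. Cornulier and Tessera [CT] extended his theorem to products of local fields.
- For metabelian groups of finite rank, Åberg [Å] characterized type $FP_n$, and Meinert [Me] computed the homological $\Sigma$-invariants. Kropholler [Kr] characterized the solvable groups of type $FP_\infty$.
- Families of triangular groups were treated by Abels–Brown [AB], Witzel [Wi] and Schesler [Sch]. Schesler proved a conjecture of Witzel on the $\Sigma$-invariants of Borel groups for classical types and sufficiently large primes.

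To my knowledge, no general criterion was known for any finite $n\ge3$.

### New results

Let $E$ be a finite-dimensional real vector space with a rational structure. Consider a finite direct sum $\mathfrak n=\bigoplus_p\mathfrak n_p$, where $\mathfrak n_p$ is a finite-dimensional nilpotent Lie algebra over $\mathbb Q_p$. Suppose each $\mathfrak n_p=\bigoplus_\alpha\mathfrak n_{p,\alpha}$ is graded by rational linear forms $\alpha\in E^*$, called *weights*.

For $i\ge1$ let $\Phi_i$ be the set of weights of $H_i(\mathfrak n):=\bigoplus_pH_i(\mathfrak n_p;\mathbb Q_p)$. Define
$$
\Xi_n=\{\lambda+t_1\alpha_1+\dots+t_r\alpha_r:\ \lambda\in\Phi_i,\ \alpha_k\in\Phi_1,\ t_k\ge0,\ i\ge1,\ r\ge0,\ i+r\le n\}.
$$
Put $N=\exp\mathfrak n$. Let $A\subset E$ be a rational lattice on which all weights are integral, and let $a\in A$ act on $\mathfrak n_{p,\alpha}$ by $p^{-\alpha(a)}$. Throughout, $n\ge1$.

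**Theorem A.** *The following are equivalent: $N\rtimes A$ is of type $C_n$; it is of type $CP_n$; $0\notin\Xi_n$.*

Let $\mathbf G$ be a linear algebraic group over a number field $F$. For a place $v\mid p$, choose a maximal connected $F_v$-split solvable subgroup $\mathbf U\rtimes\mathbf T$. Regard $\operatorname{Lie}\mathbf U(F_v)$ as a Lie algebra **over $\mathbb Q_p$**, graded by the characters of $\mathbf T$. Let $\Xi_n(v)$ be the resulting set.

**Theorem B.** *Let $S$ be a finite set of finite places and $\Gamma$ an $S$-arithmetic subgroup of $\mathbf G$. The following are equivalent: $\Gamma$ is of type $F_n$; it is of type $FP_n$; $0\notin\Xi_n(v)$ for all $v\in S$.*

Next let $\Gamma\le GL_d(\mathbb Q)$ be finitely generated and solvable. Passing to a subgroup of finite index affects neither finiteness properties nor membership of a character in a $\Sigma$-invariant. So we assume that the Zariski closure $\mathbf U\rtimes\mathbf T$ of $\Gamma$ is connected.

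Let $E=H_1(\Gamma;\mathbb R)$, and let $t(\gamma)\in\mathbf T(\mathbb Q)$ be the image of $\gamma$. Grade $\operatorname{Lie}\mathbf U(\mathbb Q_p)$ so that, in weight $\alpha$, all eigenvalues of $\operatorname{Ad}t(\gamma)$ have absolute value $p^{\alpha(\gamma)}$. Let $\mathfrak n_p$ be the subalgebra generated by the spaces of nonzero weight. It is zero for almost all $p$.

**Theorem C.** *This group $\Gamma$ is of type $F_n$ if and only if it is of type $FP_n$, if and only if $0\notin\Xi_n$. In that case a nonzero character $\chi\colon\Gamma\to\mathbb R$ lies in $\Sigma^n(\Gamma;\mathbb Z)$ if and only if no negative multiple of $\chi$ lies in $\Xi_n$.*

We define $\Sigma$-invariants using left actions and superlevel sets. Other conventions change the overall sign.

**Theorem D (Witzel's conjecture).** *Let $\mathbf B$ be a Borel subgroup of a Chevalley group of any type, and let $\Gamma=\mathbf B(\mathbb Z[1/m])$ with $m>1$. For a simple root $\alpha$ and a prime $p\mid m$, put $\alpha_p=\log_p|\alpha(\cdot)|_p$. A nonzero character $\chi$ lies outside the homotopical invariant $\Sigma^n(\Gamma)$ if and only if $-\chi$ is a nonnegative combination of at most $n$ of the $\alpha_p$.*

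For $n=2$, the condition $0\notin\Xi_n$ says that $0\notin\Phi_2$ and that no segment with endpoints in $\Phi_1$ contains $0$. These are Abels' two conditions. Their obvious analogues are not sufficient for $n=3$.

For example, let $\mathfrak h$ be the algebra of strictly upper triangular $4\times4$ matrices modulo its centre, graded by roots. The highest root $\theta$ is a weight of $H_2(\mathfrak h)$. Add a central line of weight $-3\theta$. Then $0$ lies in no $\Phi_i$ and in no triangle with vertices in $\Phi_1$. Nevertheless $0\in\Xi_3$.

### Method

Aristov [Ar] proves that $U(\mathfrak g)\to\widehat U(\mathfrak g)$ is a homological epimorphism for solvable $\mathfrak g$. He writes both sides as iterated smash products with one-dimensional factors. He then carries a homological comparison up this tower, using a relative resolution of length one at each step.

We apply a similar induction three times in §3: to coset spaces, where each factor contributes a tree; to enveloping algebras; and to the comparison of abstract and continuous cohomology. The first application resembles the Solomon–Tits shelling. It shows that certain elements of $\mathbb Z[A]$ annihilate homology. A version of the Mautner phenomenon converts this into information about the action of $N$.

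The homological results do not depend on Abels' theorem. We use that theorem, in the form given in [CT], to pass from homology to homotopy.

## 2. Setup

We use the Malcev correspondence freely. In particular, the exponentials of a family of subspaces of the $\mathfrak n_p$ generate the exponential of the subalgebra that those subspaces generate.

### The spaces

A graded lattice $\mathfrak k=\bigoplus\mathfrak k_{p,\alpha}\subset\mathfrak n$ is *admissible* if $[\mathfrak k_p,\mathfrak k_p]\subset p^2\mathfrak k_p$ for all $p$. Every graded lattice $\mathfrak l$ lies in an admissible one: take $p^2$ times the Lie ring generated by $p^{-2}\mathfrak l_p$. For $q\in E$ put
$$
K_q=\exp\bigoplus_{p,\alpha}p^{-\lfloor\alpha(q)\rfloor}\mathfrak k_{p,\alpha}.
$$
This lattice is again admissible, so $K_q$ is a compact open subgroup of $N$ by the Campbell–Hausdorff formula. We have $aK_qa^{-1}=K_{q+a}$. Define
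$$
Y=Y_{\mathfrak k}=(N\times E)/\!\sim,\qquad (g,q)\sim(gk,q)\quad(k\in K_q).
$$

Cut $E$ into bounded open cells by the integer level sets of the nonzero weights of the exterior algebras $\Lambda\mathfrak n_p$ and of a basis of $\operatorname{Hom}(A,\mathbb Z)$. Then $K_q$ is constant on cells and increases on passing to a face. Thus $Y$ is a polyhedral complex. The group $N\rtimes A$ acts on it cocompactly, with compact open stabilizers.

Fix $\chi\in E^*$, possibly zero or irrational. Put
$$
D=\{q:\chi(q)<1\},\qquad A_\chi=A\cap\ker\chi .
$$
If $\chi\ne0$, subdivide along $\{\chi=1\}$ and let $Y^+$ be the part of $Y$ over $\{\chi\ge1\}$.

**(2.1)** *If some $v\in E$ satisfies $\alpha(v)>0$ for all weights, then $Y$ is contractible. If also $\chi(v)>0$, then $Y^+$ is contractible.*

Indeed, the semiflow $(g,q)\mapsto(g,q+\tau v)$ is well defined. It moves every compact set into the copy $\{1\}\times E$ of $E$, and in the second case it preserves $Y^+$.

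### Null systems

An inclusion $\mathfrak k\subset\mathfrak k'$ induces an equivariant map $Y_{\mathfrak k}\to Y_{\mathfrak k'}$. A *system* means a direct system indexed by admissible lattices. A system $V$ is *null* if for every $\mathfrak k$ some transition map $V_{\mathfrak k}\to V_{\mathfrak k'}$ is zero.

Null systems form a Serre class, that is, they are closed under subobjects, quotients and extensions. Additive functors preserve them.

### Coefficients

A *cosheaf* $\mathcal F$ assigns an abelian group $\mathcal F_\sigma$ to each cell of $E$, with compatible maps to the groups of its faces. We write $\mathcal F_q=\mathcal F_\sigma$ for $q\in\sigma$. Let
$$
C(D;\mathcal F)=\bigoplus_{\sigma\subset D}\mathcal F_\sigma
$$
be the cellular chain complex, with faces outside $D$ omitted. Its homology $H_*(D;\mathcal F)$ is invariant under subdivision. If $D$ and $\mathcal F$ are pulled back from a quotient vector space of $E$, the homology can be computed in that quotient.

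We use the cosheaves
$$
\mathcal P_q=\mathbb Z[N/K_q],\qquad \mathcal Q^{p,\mu,e}_q=\mathbb Q_p/p^{-\lfloor\mu(q)\rfloor-e}\mathbb Z_p .
$$
Here $e\in\mathbb Z$, the form $\mu$ is integral on $A$, and $a\in A$ acts on $\mathbb Q_p$ by $p^{-\mu(a)}$. Note that $H_*(D;\mathcal P)$ equals $H_*(Y)$ if $\chi=0$, and $H_*(Y,Y^+)$ otherwise.

Write $\operatorname{cone}$ for the set of nonnegative linear combinations. A linear subspace $W\subset E^*$ is *$(\mathfrak n,\chi,\mu)$-balanced* if $W=\operatorname{cone}(\chi,\mu,\Psi)$ for some, possibly empty, set $\Psi$ of weights of $\mathfrak n$. There are finitely many such subspaces. Since $-\chi,-\mu\in W$, we have
$$
-\chi\in\operatorname{cone}(\mu,\Psi),\qquad-\mu\in\operatorname{cone}(\chi,\Psi),\qquad W=\operatorname{span}(\mu,\Psi)=\operatorname{span}(\chi,\Psi).\tag{2.2}
$$
In particular, $W$ is rational.

## 3. One factor at a time

**Lemma 1.** *Let $\mathcal Q$ be $\mathcal Q^{p,\mu,e}$, or the constant cosheaf $\mathbb Z$, in which case put $\mu=0$. For every $(\mathfrak n,\chi,\mu)$-balanced $W$ of dimension $d$, choose any $a_W\in A\cap W^\perp$. Then $\prod_W(a_W-1)$ annihilates $H_d(D;\mathcal P\otimes\mathcal Q)$. In particular, this group vanishes if there is no such $W$.*

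*Proof.* **Normal forms.** Choose homogeneous elements $b_1,\dots,b_m$ that form $\mathbb Z_p$-bases of the $\mathfrak k_p$, in such a way that each tail $b_i,\dots,b_m$ spans an ideal. Let $b_i\in\mathfrak n_{p_i,\beta_i}$. This writes $N$ as an iterated semidirect product of the groups $\exp(\mathbb Q_{p_i}b_i)$.

A *word* is an element
$$
g=\exp(x_1b_1)\cdots\exp(x_mb_m),\qquad 0\le x_i\in\mathbb Z[1/p_i].
$$
It is *$q$-reduced* if $x_i<p_i^{-\lfloor\beta_i(q)\rfloor}$ as real numbers, for all $i$. The permitted values of $x_i$ are a set of representatives for $\mathbb Q_{p_i}/p_i^{-\lfloor\beta_i(q)\rfloor}\mathbb Z_{p_i}$. Peeling off the first factor and inducting on $m$ shows that every coset in $N/K_q$ contains exactly one $q$-reduced word. So these words form a basis of $\mathcal P_q$.

For a fixed word $g$, the set of $q\in D$ at which it is reduced is an open convex polyhedron
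$$
D_g=D\cap\bigcap_{x_i\ne0}\{\beta_i<c_i\},\qquad c_i\in\mathbb Z .
$$
Put $\Psi_g=\{\beta_i:x_i\ne0\}$ and $W(g)=\operatorname{span}(\chi,\Psi_g)$.

**Two filtrations.** Suppose a face map of $\mathcal P$ sends the basis word $g$ to the basis word $g'$. Then $W(g')\subset W(g)$, because the reduction can be performed inside the subgroup $\exp\bigoplus_{\alpha\in W(g)}\mathfrak n_{p,\alpha}$.

Hence the words with $\dim W(g)\le d$ span an $A_\chi$-invariant subcosheaf. The successive quotients of this finite filtration are
$$
\bigoplus_{\dim W=d}\mathcal P^W,
$$
where $\mathcal P^W$ has as basis the reduced words with $W(g)=W$.

Let $\nu(g)\in\mathbb N^m$ list the numbers of nonzero base-$p_i$ digits of the $x_i$. If $g'\ne g$, then the first coordinate that changes is replaced by a proper truncation of its expansion. So $\nu(g')<\nu(g)$ lexicographically. This gives a well-ordered exhaustive filtration of $C(D;\mathcal P^W\otimes\mathcal Q)$. Its quotients are direct sums of complexes $C(D_g;\mathcal Q)$ with $W(g)=W$.

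**The pieces.** We claim that $H_j(D_g;\mathcal Q)=0$ unless $W(g)$ is balanced and $j=\dim W(g)$.

Let $P$ be a nonempty polyhedron defined by inequalities $\phi_k<c_k$, and let $W'$ be the span of the $\phi_k$. If $\operatorname{cone}(\phi_k)=W'$, then $P$ is bounded modulo $W'^\perp$, and $H_*(E,E\setminus P)$ is concentrated in degree $\dim W'$. Otherwise $\overline P$ is homeomorphic to a closed half-space, and this homology vanishes. This proves the claim for $\mathcal Q=\mathbb Z$.

The group $\mathbb Q_p/p^{-l}\mathbb Z_p$ has generators $[c]=p^{-c}$ for $c>l$. They are subject to the independent relations $p[c]-[c-1]$, where $[l]=0$. This presentation is compatible with increasing $l$. For $\mathcal Q=\mathcal Q^{p,\mu,e}$ it gives an exact sequence
$$
0\to B\to B\to C(D_g;\mathcal Q)\to0,\qquad B=\bigoplus_{c\in\mathbb Z}C(D_g\cap\{\mu<c-e\};\mathbb Z).
$$
So $H_*(D_g;\mathcal Q)$ vanishes unless $\operatorname{cone}(\chi,\mu,\Psi_g)$ is a subspace. By (2.2) that subspace is then $W(g)$, and the sequence gives vanishing below degree $\dim W(g)$. The homology also vanishes above that degree, since $D_g$ and $\mathcal Q$ are pulled back from $E/W(g)^\perp$. This proves the claim.

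**Conclusion.** By induction along the well-ordered filtration, $H_j(D;\mathcal P^W\otimes\mathcal Q)$ vanishes unless $W$ is balanced and $j=\dim W$. Therefore $H_d(D;\mathcal P\otimes\mathcal Q)$ is an $A_\chi$-subquotient of
$$
\bigoplus_{W\text{ balanced},\ \dim W=d}H_d(D;\mathcal P^W\otimes\mathcal Q).
$$
For balanced $W$, both $D$ and $\mathcal P^W\otimes\mathcal Q$ are pulled back from $E/W^\perp$. The element $a_W$ fixes the words and the coefficients, and translates along $W^\perp$. So it acts trivially on the summand indexed by $W$. ∎

From now on $\mathfrak m$ denotes a graded ideal of $\mathfrak n$, and $M=\exp\mathfrak m$. A bar denotes the objects attached to $\bar{\mathfrak n}=\mathfrak n/\mathfrak m$ and to the image of $\mathfrak k$.

**Lemma 2.** *(a) Every weight of $H_s(\mathfrak m_p)$ is a weight of $H_s(\mathfrak n_p)$ plus a sum of weights of $\bar{\mathfrak n}_p$.*

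*(b) Every weight of $H_i(\mathfrak n_p)$ is a weight of some $H_s(\mathfrak m_p)$, with $0\le s\le i$, plus a sum of weights of $\bar{\mathfrak n}_p$.*

*Empty sums are allowed.*

*Proof.* Using a chain of graded ideals, we may assume that $\mathfrak n_p=\mathfrak m_p\rtimes\mathbb Q_px$ with $x$ homogeneous. Then $U(\mathfrak n_p)$ is an Ore extension of $U(\mathfrak m_p)$. Its relative resolution of length one gives the graded exact sequence
$$
0\to H_s(\mathfrak m_p)/xH_s(\mathfrak m_p)\to H_s(\mathfrak n_p)\to\mathbb Q_px\otimes H_{s-1}(\mathfrak m_p)^x\to0 .
$$
This proves (b). Since $x$ acts nilpotently, homogeneous lifts of a basis of the left-hand term generate $H_s(\mathfrak m_p)$ over $\mathbb Q_p[x]$. This proves (a). ∎

Below, group homology always means homology of abstract groups.

**Lemma 3.** *Let $K=\prod_pK_p$ be a compact open subgroup of $M$, and let $s\ge1$. There is a homomorphism*
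$$
\theta_K\colon H_s(\mathfrak m)\to H_s(M,K;\mathbb Z)
$$
*with finite cokernel, whose kernel is a direct sum of lattices in the spaces $H_s(\mathfrak m_p)$. It is compatible with enlarging $K$ and with continuous automorphisms of $M$.*

*Proof.* The inclusion $K\to M$ is the rationalization of a nilpotent group. So $\tilde H_*(M;\mathbb Z)=\tilde H_*(K;\mathbb Q)$ by [HMR]. Hence $H_*(M,K;\mathbb Q)=0$ and $\tilde H_*(M;\mathbb Q/\mathbb Z)=0$. It follows that
$$
H_s(M,K;\mathbb Z)\cong H_{s+1}(M,K;\mathbb Q/\mathbb Z)\cong H_s(K;\mathbb Q/\mathbb Z)\cong\bigoplus_pH_s(K_p;\mathbb Q_p/\mathbb Z_p).
$$
The last step holds because, for a prime $\ell\ne p$, the nilpotent group $K_p$ is uniquely $\ell$-divisible and hence $\mathbb F_\ell$-acyclic.

Abstract and continuous cohomology of $K_p$ with coefficients in $\mathbb Z/p^c$ agree and are finite. This is true for $\mathbb Z_p$, because $\mathbb Z_p/\mathbb Z$ is uniquely $p$-divisible. It follows for $K_p$ by comparing Hochschild–Serre spectral sequences along a central series with factors $\mathbb Z_p$.

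So the Pontryagin dual of $H_s(K_p;\mathbb Q_p/\mathbb Z_p)$ is the finitely generated $\mathbb Z_p$-module $H^s_{\rm cts}(K_p;\mathbb Z_p)$. Lazard's theorem [La, V.2.4.10] gives a natural isomorphism
$$
H^s_{\rm cts}(K_p;\mathbb Q_p)\cong H^s(\mathfrak m_p)^{K_p}=H^s(\mathfrak m_p).
$$
The action of $K_p$ is trivial here because $\operatorname{Ad}\exp x=\exp\operatorname{ad}x$. Thus the map $H^s_{\rm cts}(K_p;\mathbb Z_p)\to H^s(\mathfrak m_p)$ has finite kernel, and its image is a lattice. Let $\theta_K$ be the sum over $p$ of the Pontryagin duals of these maps. ∎

## 4. Passing to quotients

Put
$$
J(D)=\ker\big(C(D;\mathcal P)\to C(D;\bar{\mathcal P})\big).
$$
This is a complex of $N\rtimes A_\chi$-modules. We write $H_*(M;J(D))$ for its hyperhomology.

**Proposition 4.** *There is a spectral sequence of systems of $A_\chi$-modules*
$$
H_d(D;\mathcal E^s)\ \Longrightarrow\ H_{d+s-1}(M;J(D))\qquad(d\ge0,\ s\ge1).
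$$
*Modulo null systems, $\mathcal E^s$ has a finite filtration with quotients $\bar{\mathcal P}\otimes\mathcal Q^{p,\mu,e}$. Here $\mu$ runs through the weights of the spaces $H_s(\mathfrak m_p)$, with multiplicity, and each $e$ is a nondecreasing function of $\mathfrak k$.*

*Proof.* Filter $J(D)$ by the dimension of cells, and put $M_q=M\cap K_q$. The kernel of $\mathcal P_q\to\bar{\mathcal P}_q$ is induced from the $MK_q$-module $\ker(\mathbb Z[M/M_q]\to\mathbb Z)$. Its $M$-homology in degree $s-1$ is therefore
$$
\mathcal E^s_q=\operatorname{Ind}_{\bar K_q}^{\bar N}H_s(M,M_q;\mathbb Z).
$$
This gives the spectral sequence.

As $\mathfrak k$ grows, the groups $M_q$ exhaust $M$, so each element of $H_s(M,M_q;\mathbb Z)$ eventually dies. Hence the finite cokernels of the maps $\theta_{M_q}$ form a null system, and their kernels $L_q$ exhaust $H_s(\mathfrak m)$. The nullity is uniform in $q$, because the original cells form finitely many $A$-orbits. So we may replace $\mathcal E^s_q$ by $\operatorname{Ind}_{\bar K_q}^{\bar N}(H_s(\mathfrak m)/L_q)$.

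Choose a graded $\bar N$-invariant flag in $H_s(\mathfrak m)$ with one-dimensional quotients, on which $\bar N$ acts trivially. A quotient $\mathbb Q_p$ of weight $\mu$ contributes the cosheaf $\bar{\mathcal P}_q\otimes\mathbb Q_p/L'_q$, where the $L'_q$ are lattices with $L'_{q+a}=p^{-\mu(a)}L'_q$.

Let $e=e(\mathfrak k)$ be the largest integer such that $p^{-\lfloor\mu(q)\rfloor-e}\mathbb Z_p\subset L'_q$ for all $q$. By finiteness of the set of orbits, $e$ exists and the indices of these inclusions are bounded in $q$. Moreover $e$ is nondecreasing and unbounded as a function of $\mathfrak k$. So the surjection $\mathcal Q^{p,\mu,e}\to\mathbb Q_p/L'$ has null kernel. ∎

Let $U\subset E^*$ be the span of the weights of $\bar{\mathfrak n}$. Call a system $V$ of $A_\chi$-modules *small* if $fV$ is null for some product
$$
f=(a_1-1)\cdots(a_l-1),\qquad a_k\in A_\chi\setminus U^\perp,\quad l\ge0 .
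$$
Small systems form a Serre class containing the null systems. If a balanced subspace $W$ does not contain $U$, then $A\cap W^\perp$ contains an element outside $U^\perp$, because $W$ is rational. Hence:

**(4.1)** *The system $H_d$ in Lemma 1, taken for $\mathfrak n$ or for $\bar{\mathfrak n}$, is small unless some balanced subspace of dimension $d$ contains $U$.*

A module is *smooth* if its vectors have open stabilizers in $\bar N$. The next lemma is a form of the Mautner phenomenon.

**Lemma 5.** *Let $V$ be a small system of smooth $\bar N\rtimes A_\chi$-modules. Suppose the coinvariants $V_{\exp\mathfrak z}$ are null for every nonzero graded ideal $\mathfrak z\subset\bar{\mathfrak n}$. Then $V$ is null.*

*Proof.* Take $f$ as in the definition of smallness. Let $\mathfrak z_k$ be the subalgebra generated by the weight spaces with $\alpha(a_k)\ne0$. It is nonzero, and it is an ideal because the remaining weight spaces normalize it. Put $Z_k=\exp\mathfrak z_k$, and let $I_k\subset\mathbb Z[\bar N]$ be the ideal generated by the elements $z-1$ with $z\in Z_k$.

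If a smooth vector is fixed by $a_k$, then its stabilizer in $\bar N$ is open and normalized by $a_k$. The stabilizer therefore contains every element contracted by $a_k$ or by $a_k^{-1}$. So it contains $Z_k$.

Let $X$ be a smooth module killed by $f$. By the last paragraph, $(a_2-1)\cdots(a_l-1)$ kills the quotient of $X$ by its submodule $X^{Z_1}$. Induction on $l$ gives $I_1\cdots I_lX=0$.

Now fix $\mathfrak k$. Since each $V/I_kV$ is null, $V_{\mathfrak k}$ maps into $I_1\cdots I_lV_{\mathfrak k'}$ for some $\mathfrak k'$. For some $\mathfrak k''$, the image of $V_{\mathfrak k'}$ in $V_{\mathfrak k''}$ is killed by $f$, and hence by $I_1\cdots I_l$. So $V_{\mathfrak k}\to V_{\mathfrak k''}$ is zero. ∎

## 5. The main computation

**Theorem 6.** *(a) The systems $\tilde H_j(Y)$ are null for all $j<n$ if and only if $0\notin\Xi_n$.*

*(b) Suppose $0\notin\Xi_n$ and $\chi\ne0$. The systems $\tilde H_j(Y^+)$ are null for all $j<n$ if and only if no negative multiple of $\chi$ lies in $\Xi_n$.*

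We prove both parts together. In (a) take $\chi=0$ and $\varepsilon=0$. In (b) take $\varepsilon=1$.

### Sufficiency

Assume that $-t\chi\notin\Xi_n$ for all $t\ge0$. Let $C=C(D;\mathcal P)$, augmented by $\mathbb Z$ in degree $-1$ when $\chi=0$. We show that $H_j(C)$ is null for $j<n+\varepsilon$. This gives (a) directly. It then gives (b) by the exact sequence of the pair $(Y,Y^+)$.

Suppose instead that $j<n+\varepsilon$ is the least degree in which $H_j(C)$ is not null. Choose a graded ideal $\mathfrak m$ maximal with the property that
$$
V=H_j(C)_M
$$
is not null. These modules are smooth. By maximality and Lemma 5, $V$ is not small.

Let $\Psi\subset\Phi_1$ be the set of weights of $H_1(\bar{\mathfrak n})$. It spans $U$, and every weight of $\bar{\mathfrak n}$ is a nonempty sum of its elements.

**Step 1: $\bar C$ is acyclic.** The system $V$ is a subquotient of $H_j(D;\mathcal P)$. So (4.1) gives $\dim U\le j$.

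Let $\chi=0$. If $0$ were in the convex hull of $\Psi$, Carathéodory's theorem would give a positive relation among at most $j+1\le n$ elements of $\Phi_1$. Normalizing one coefficient to $1$ would give $0\in\Xi_n$. So $\Psi$ lies in an open half-space, and $\bar Y$ is contractible by (2.1).

Let $\chi\ne0$. Then
$$
-\chi\notin\operatorname{cone}\Psi.\tag{5.1}
$$
Otherwise $-\chi$ would be a positive combination of at most $j\le n$ elements of $\Phi_1$, and a positive multiple of it would lie in $\Xi_n$. By (2.2) and (5.1), there is no $(\bar{\mathfrak n},\chi,0)$-balanced subspace. So $\bar C$ is acyclic by Lemma 1.

**Step 2: finding a relation.** By Step 1, the inclusion $J(D)\to C$ is a quasi-isomorphism. Consider the spectral sequence $H_s(M;H_l(C))\Rightarrow H_{s+l}(M;C)$. By minimality of $j$, it identifies $H_j(M;J(D))$ with $V$ modulo null systems. So $H_j(M;J(D))$ is not small.

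Proposition 4 and (4.1) now provide:

- integers $d\ge0$ and $s\ge1$ with $d+s-1=j$;
- a weight $\mu$ of $H_s(\mathfrak m)$;
- an $(\bar{\mathfrak n},\chi,\mu)$-balanced subspace $W\supset U$ of dimension $d$.

By (2.2), $-\mu\in\operatorname{cone}(\chi,\Psi)$. By Lemma 2(a), $\mu\in\lambda+\operatorname{cone}\Psi$ for some $\lambda\in\Phi_s$. Hence
$$
-\lambda\in\operatorname{cone}(\chi,\Psi)\subset W.
$$
Choose $t\ge0$ with $-\lambda-t\chi\in\operatorname{cone}\Psi$. If $\chi\ne0$, choose $t$ maximal, which is possible by (5.1). By Carathéodory's theorem,
$$
-\lambda-t\chi=t_1\alpha_1+\dots+t_r\alpha_r
$$
with $t_k>0$ and linearly independent $\alpha_k\in\Psi$.

Clearly $r\le d$. If $\chi\ne0$ then $r<d$, since otherwise the $\alpha_k$ would be a basis of $W$ and $t$ could be increased. So
$$
s+r\le s+d-\varepsilon=j+1-\varepsilon\le n .
$$
Therefore $-t\chi=\lambda+\sum t_k\alpha_k\in\Xi_n$, a contradiction.

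### Necessity

Suppose there is a relation
$$
t\chi+\lambda+t_1\alpha_1+\dots+t_r\alpha_r=0,\qquad t>0,\quad t_k\ge0,\quad\lambda\in\Phi_i,\quad\alpha_k\in\Phi_1,
$$
with $i+r\le n$. Choose one with $i+r$ minimal. Then all $t_k$ are positive.

If $\chi=0$, the $\alpha_k$ are linearly independent, by Carathéodory's theorem applied to $-\lambda$. If $\chi\ne0$, then $\lambda,\alpha_1,\dots,\alpha_r$ are linearly independent. Otherwise $-t\chi$ would be a positive combination of a proper subfamily, and rescaling would give a relation with smaller $i+r$. So in this case $\chi,\alpha_1,\dots,\alpha_r$ are also independent.

Choose $\mathfrak m$ so that $\bar{\mathfrak n}$ is abelian, with one line of each weight $\alpha_k$. Then $U=\operatorname{span}(\alpha_k)$, and $W=U+\mathbb R\chi$ has dimension $w=r+\varepsilon$. By Lemma 2(b), some $H_s(\mathfrak m_p)$ with $s\le i$ has a weight $\mu$ satisfying
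$$
t\chi+\mu+\sum t'_k\alpha_k=0,\qquad t'_k>0.\tag{5.2}
$$
We may take $s\ge1$. Indeed, if $w>0$ then $\mu\ne0$, and if $w=0$ then $\mathfrak m=\mathfrak n$ and we take $s=i$.

**Step 1: $Z=H_w(D;\bar{\mathcal P}\otimes\mathcal Q^{p,\mu,e})$ is not small.** Compute $Z$ in the $w$-dimensional space $E/W^\perp$. There it is the group of finite cycles of top dimension. Any $a\in A_\chi\setminus U^\perp$ translates this space nontrivially, so $a-1$ is injective on $Z$. It therefore suffices to show that $Z$ is not null.

Take $x_k$ in the $k$-th factor of $\bar N$, and take $y\in\mathbb Q_p$. Orient the top cells in $D$ coherently. Give each of them as coefficient the image of
$$
(x_1-1)\cdots(x_r-1)\otimes y\ \in\ \mathbb Z[\bar N]\otimes\mathbb Q_p .
$$
The boundary terms cancel. The coefficient vanishes where some $\alpha_k$ or $\mu$ is large, and $\chi<1$ on $D$. So by (5.2) the support is bounded, and we obtain an element of $Z_{\mathfrak k}$.

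Its image in $Z_{\mathfrak k'}$ is given by the same formula. For any given $\mathfrak k'$, choosing the $x_k$ and $y$ of large absolute value makes the coefficient of a prescribed cell nonzero. So $Z$ is not null.

**Step 2: hyperhomology is not null.** By (2.2), for any $\mu'$, every $(\bar{\mathfrak n},\chi,\mu')$-balanced subspace lies in $W$ and contains $\chi$. It contains $U$ only if it equals $W$.

By (4.1), modulo small systems all the filtration quotients in Proposition 4 have homology concentrated in degree $w$. So modulo small systems the spectral sequence degenerates, and $Z$ is a subquotient of its abutment. Hence
$$
H_l(M;J(D))\ \text{ is not null, where }\ l=w+s-1<n+\varepsilon.\tag{5.3}
$$

**Step 3: conclusion in case (a).** The space $\bar Y$ is contractible by (2.1), so $J(E)$ computes $\tilde H_*(Y)$. If these systems were null below degree $n$, then $H_l(M;J(E))$ would be null. This contradicts (5.3).

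**Step 4: conclusion in case (b).** The space $\bar Y^+$ is contractible by (2.1), so $J^+=\ker(J(E)\to J(D))$ computes $\tilde H_*(Y^+)$. Suppose these systems are null below degree $n$. Then the last term of the exact sequence
$$
H_l(M;J(E))\to H_l(M;J(D))\to H_{l-1}(M;J^+)
$$
is null. We show that the first map has null image, which contradicts (5.3).

Choose $a\in A\cap U^\perp$ with $\chi(a)>0$. Every $(\bar{\mathfrak n},0,\mu')$-balanced subspace lies in $U$. So Lemma 1 and Proposition 4, applied with the zero character, show that $(a-1)^bH_l(M;J(E))$ is null for some $b$.

Let $z$ be a class killed by $(a-1)^b$. For every $c$ it is an integral combination of $a^cz,\dots,a^{c+b-1}z$. For large $c$ these classes are represented over $\{\chi\ge1\}$. So $z$ maps to zero in $H_l(M;J(D))$, as required. ∎

## 6. Proofs of Theorems A, B and C

Form the mapping telescope of the spaces $Y_{\mathfrak k}$ along a cofinal sequence of lattices. It is contractible, since every finite subcomplex of a $Y_{\mathfrak k}$ eventually maps into $\{1\}\times E$. Its finite stages are cocompact and equivariantly homotopy equivalent to the $Y_{\mathfrak k}$.

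We use Brown's criterion, proved in [Br] for discrete groups and in [CC] for totally disconnected groups. Suppose a group acts on a contractible complex with a cocompact filtration, and the cell stabilizers are of type $F_\infty$ (respectively, compact open). Then the group is of type $FP_n$ (respectively, $CP_n$) exactly when the reduced homology systems of the filtration are null below degree $n$. The same holds for $F_n$ and $C_n$, with homotopy groups in place of homology.

**Proof of Theorem A.** By Theorem 6(a), $CP_n$ is equivalent to $0\notin\Xi_n$. By [AT], $C_1$ is equivalent to $CP_1$, and for $n\ge2$ the property $C_n$ is equivalent to $C_2$ together with $CP_n$.

Finally, [CT, Theorem E and §1.4] shows that $N\rtimes A$ is compactly presented if $0\notin\Phi_2$ and no segment with endpoints in $\Phi_1$ contains $0$. This is the condition $0\notin\Xi_2$. ∎

In particular, if $0\notin\Xi_n$, then the homotopy systems of $Y$ are null below degree $n$.

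**Proof of Theorem B.** By [Ti, Theorem 3.1], $\Gamma$ is of type $F_n$ (respectively, $FP_n$) if and only if $\mathbf G(F_v)$ is of type $C_n$ (respectively, $CP_n$) for all $v\in S$.

The subgroup $\mathbf U(F_v)\rtimes\mathbf T(F_v)$ is cocompact in $\mathbf G(F_v)$ by [BT, §9]. Embed the cocharacter lattice $A$ of $\mathbf T$ by $a\mapsto a(p^{-1})$. Then $\mathbf U(F_v)\rtimes A$ is closed and cocompact, and it has the form considered in Theorem A. A group and a closed cocompact subgroup have the same compactness properties [AT]. ∎

**Proof of Theorem C.** Choose a finite set $S$ of primes with $\Gamma\le GL_d(\mathbb Z[1/S])$. After passing to a subgroup of finite index, keeping the same $E$, we may assume that all weights are integral on the image $A$ of $\Gamma$ in $E$. Write $\gamma=u(\gamma)t(\gamma)$, and let $a(\gamma)\in A$ be the image of $\gamma$. The group $N$ is normal in $U_S=\prod_{p\in S}\mathbf U(\mathbb Q_p)$.

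*The action.* The automorphisms $a(\gamma)^{-1}\operatorname{Ad}t(\gamma)$ commute, are semisimple, and have eigenvalues of absolute value one. So they form a bounded group. The admissible lattices in $\operatorname{Lie}U_S$ invariant under this group are cofinal.

For such a lattice let $L_q\subset U_S$ be the groups of §2, and put $K_q=N\cap L_q$. Since $U_S/N$ has only weight zero, we have $NL_q=NL_0$, and so $N/K_q=NL_0/L_q$. Take the lattice so large that $L_0$ contains $u(\gamma)$ for all $\gamma$ in a finite symmetric generating set. Then
$$
\gamma\cdot(gL_q,q)=\big(\gamma g\,t(\gamma)^{-1}L_{q+a(\gamma)},\ q+a(\gamma)\big)
$$
defines an action of $\Gamma$ on $Y$. It is compatible with enlarging the lattice.

*Stabilizers.* On a cell stabilizer $a(\gamma)=0$, so $t(\gamma)$ lies in a finite group and $u(\gamma)$ is bounded in $U_S$. The stabilizer therefore preserves a lattice in $\mathbb Q^d$. Being solvable, it is polycyclic by Malcev's theorem, and so it is of type $F_\infty$.

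*Cocompactness.* The group $[\Gamma,\Gamma]$ is Zariski dense in the unipotent derived group $\mathbf H'$ of $\mathbf U\rtimes\mathbf T$. So it contains an arithmetic subgroup of $\mathbf H'$, and its closure $\Lambda$ is open in $\prod_{p\in S}\mathbf H'(\mathbb Q_p)$.

Choose $\gamma$ on which no nonzero weight vanishes. Since $\gamma$ normalizes $\Lambda$, this group contains all elements contracted by $\gamma$ or $\gamma^{-1}$. The semisimple part of $\gamma$ is conjugate to $t(\gamma)$ under $\mathbf U(\mathbb Q)$. So these elements generate a conjugate of $N$, which is $N$ itself. Thus $\Lambda\supset N$, and $[\Gamma,\Gamma]$ is transitive on the cells of $Y$ over each cell of $E$. The action of $\Gamma$ is therefore cocompact.

Brown's criterion, Theorem 6(a) and Theorem A now give the first assertion.

*The $\Sigma$-invariants.* Brown's criterion has a version for characters. See [BHQ, Theorem B], and Meinert's homological version cited there. It says that $\chi\in\Sigma^n(\Gamma;\mathbb Z)$ exactly when the spaces $Y_{\mathfrak k}\cap\{\chi\ge c\}$ have null reduced homology below degree $n$, as $\mathfrak k$ grows and $c\to-\infty$. For $\Sigma^n(\Gamma)$ one uses homotopy groups.

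We may fix $c=1$. Indeed, given $v\in E$, the formula $(g,q)\mapsto(g,q+\tau v)$ for $0\le\tau\le1$ defines a homotopy of maps $Y_{\mathfrak k}\to Y_{\mathfrak k'}$ once $\mathfrak k'$ is large. Taking $\chi(v)>0$, we can absorb any change of level by enlarging the lattice. Theorem 6(b) completes the proof. ∎

## 7. Proof of Theorem D

The group $\Gamma$ is finitely generated and Zariski dense in $\mathbf B$. The weights of $\mathfrak n$ are the positive roots, with one copy of the root system for each $p\mid m$. The set $\Phi_1=\{\alpha_p\}$ is a basis of $E^*$; we call its elements simple.

By Kostant's theorem [Ko], the weights of $H_i(\mathfrak n_p)$ are the $\rho-w\rho$, where $w$ runs over the Weyl group elements of length $i$ and $\rho$ is half the sum of the positive roots. Such a weight is a nonzero nonnegative combination of the at most $i$ simple roots occurring in a reduced word for $w$.

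So the positive multiples of elements of $\Xi_n$ are exactly the nonzero nonnegative combinations of at most $n$ simple weights. Theorem C now shows that $\Gamma$ is of type $F_\infty$, and gives the stated formula for $\Sigma^n(\Gamma;\mathbb Z)$.

By [Re], we have $\Sigma^1(\Gamma)=\Sigma^1(\Gamma;\mathbb Z)$, and $\Sigma^n(\Gamma)=\Sigma^2(\Gamma)\cap\Sigma^n(\Gamma;\mathbb Z)$ for $n\ge2$. It remains to show that every $\chi\in\Sigma^2(\Gamma;\mathbb Z)$ lies in $\Sigma^2(\Gamma)$.

If $-\chi\notin\operatorname{cone}\Phi_1$, then $Y^+$ is contractible by (2.1). So assume that $-\chi$ is a positive combination of at least three simple weights.

**Case 1: the line $\mathbb R\chi$ is rational.** Restrict the grading to $\ker\chi\subset E$. The new set $\Xi_2$ is the image of the old one in $E^*/\mathbb R\chi$, so it avoids $0$. The associated space is the part of $Y$ over $\{\chi=0\}$. The kernel of $\chi$ in $\Gamma$ acts cocompactly on it, with polycyclic stabilizers. By Theorem A and Brown's criterion, this kernel is finitely presented. By [Re, Satz C], this implies $\chi\in\Sigma^2(\Gamma)$.

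**Case 2: the line $\mathbb R\chi$ is irrational.** Put $E^+=\{\chi\ge1\}$. No weight is proportional to $\chi$, so each element of a root group $X_\beta$ lies in some $K_q$ with $q\in E^+$. These groups $K_q$ therefore generate $N$, and $Y^+$ is connected.

We show that $\pi=\pi_1(Y^+)$ is metabelian for every $\mathfrak k$. This suffices, because the composite of two transition maps that vanish on $H_1$ then vanishes on $\pi_1$.

Let $1\to\pi\to\tilde N\to N\to1$ be the group of lifts of elements of $N$ to the universal cover of $Y^+$. Fixing a lift of $E^+$ lifts each $K_q$, $q\in E^+$, to a point stabilizer. These stabilizers generate $\tilde N$. The lift of an element $x$ does not depend on $q$, since $\{q\in E^+:x\in K_q\}$ is convex. So $\tilde N$ is generated by lifted root groups $\tilde X_\beta$.

If $\chi(v)\ge0$, the group $N_v=\langle X_\beta:\beta(v)>0\rangle$ lifts homomorphically, because each of its finite subsets lies in some $K_{q+\tau v}$. In particular, the group generated by the root groups in any plane not containing $\chi$ lifts homomorphically.

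The group $N$ is presented by its root groups and the Chevalley commutator relations, each of which involves only one plane. So $\pi=1$ unless some plane $W$ spanned by weights contains $\chi$. By irrationality there is at most one such plane. Assume it exists, and put
$$
P=\langle\tilde X_\beta:\beta\in W\rangle,\qquad R=\langle\tilde X_\beta:\beta\notin W\rangle .
$$
Then $\pi$ is the normal closure of $\pi\cap P$.

Let $v\in W^\perp$. Each generator of $P$ lies in a common $K_q$ with any given finite subset of $N_v$, and it normalizes $N_v$. So $P$ normalizes the lift of $N_v$. Since this lift embeds in $N$, it is centralized by $\pi\cap P$. These lifts generate $R$. Consequently $R$ is normal in $\tilde N$, we have $\pi=\pi\cap P$, and $\pi$ centralizes $R$. In particular, $\pi\cap R$ is abelian. It remains to show that $\tilde N/R$ is abelian.

The plane $W$ contains at most one simple weight, since $\chi$ has at least three nonzero coordinates. By the Jacobi identity, the root spaces outside $W$ and their pairwise brackets span an ideal of $\mathfrak n$. The quotient is generated by at most one simple root space. So every nonsimple weight $\beta\in W$ has $\mathfrak n_\beta=[\mathfrak n_\gamma,\mathfrak n_{\gamma'}]$ for some $\gamma,\gamma'\notin W$.

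The plane spanned by $\gamma$ and $\gamma'$ does not contain $\chi$. So $\langle X_\gamma,X_{\gamma'}\rangle$ lifts homomorphically, and it contains $X_\beta$. Hence $\tilde X_\beta\subset R$. Thus $\tilde N/R$ is generated by at most one root group, and is abelian. ∎
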